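\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\cj}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\br}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}

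\begin{document}

\title[Absence of shocks for weakly dispersive Burgers equations]
{Absence of shocks and global regularity for weakly dispersive Burgers equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fractional Korteweg--de Vries equation with dispersion $|D|^\al\dx$, $\al\le1$, together with finite-depth perturbations of the type that leads from the Benjamin--Ono equation to the intermediate long wave equation. On the real line we prove, for every $\al>\frac13$, that a smooth solution cannot break down while it stays bounded. This establishes the no-shock conjecture of Klein and Saut in the whole energy-subcritical range. On the circle we prove that all smooth solutions are global in the whole mass-subcritical range $\al>\frac12$; this was known for $\al>\frac23$. We also obtain global smooth solutions on the line for data of small energy norm in the mass-supercritical range $\frac5{11}<\al<\frac12$.
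\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the following family of nonlocal dispersive equations:
\begin{equation}\label{eq}
\begin{cases}
\dt u-(|D|^\al\dx+\QQ)u=\dx(u^2)\\
u|_{t=0}=\uin,
\end{cases}
\qquad (t,x)\in\R\times\M .
\end{equation}
Here $\M$ is $\R$ or $\T=\R/(2\pi\Z)$, the unknown $u$ is real-valued, $D=-i\dx$, and $0<\al\le1$. The operator $\QQ=iq(D)$ has a real, odd, measurable symbol $q$ with
\begin{equation}\label{q}
|q(\xi)|\le L\min(|\xi|,1).
\end{equation}
For $q=0$, \eqref{eq} is the fractional KdV equation, which is the Benjamin--Ono equation (BO) when $\al=1$.

The term $\QQ$ accounts for finite depth. For example, the dispersion relation
\begin{equation}\label{depth}
\xi\,(\xi\coth\delta\xi)^\al=\xi|\xi|^\al+q_\delta(\xi)
\end{equation}
satisfies \eqref{q} uniformly in the depth $\delta\ge1$. For $\al=1$ it gives the intermediate long wave equation (ILW), up to a Galilean transform. This way of viewing ILW was used by Ifrim and Saut \cite{IS} and by Chapouto, Li, Oh, and Pilod \cite{CLOP}; the latter proved global well-posedness in $L^2$ on both $\R$ and $\T$. The Whitham equation with surface tension \cite{KLPS}, with dispersion relation $\xi\big((1+\xi^2)\tanh(\xi)/\xi\big)^{1/2}$, is of the form \eqref{eq} with $\al=\frac12$.

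The basic question about \eqref{eq} is how much dispersion is needed to stop the shock formation of the Burgers equation. Shocks do form for $-1<\al<0$; see \cite{Hur,OP}. For BO and ILW they do not. To discuss the range in between, recall the conservation laws
\begin{equation}\label{cons}
\text{mass: }\int_\M u^2dx,\qquad
\text{Hamiltonian: }\frac12\int_\M u\Big(|D|^\al+\frac{q(D)}{D}\Big)u\,dx+\frac13\int_\M u^3dx .
\end{equation}
The energy space is $H^{\al/2}$. By scaling, the equation is mass-critical for $\al=\frac12$ and energy-critical for $\al=\frac13$.

Since the linear part is a skew-adjoint Fourier multiplier, the classical energy method \cite{BS,Kato,ABFS} gives the following local theory. For $s>\frac32$ and $\uin\in H^s(\M)$ there is a unique maximal solution $u\in C([0,T^*);H^s)$. It conserves \eqref{cons}, depends continuously on $\uin$ on compact subintervals of $[0,T^*)$, and takes values in $H^\infty$ if $\uin\in H^\infty$. Moreover,
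\begin{equation}\label{BKM}
T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\|\dx u(t)\|_{L^\infty}dt=\infty .
\end{equation}
The equation is invariant under $(t,x)\mapsto(-t,-x)$, so we only discuss positive times.

Klein and Saut \cite[Section 2.1]{KS} formulated the following conjectures for $q=0$ and $0<\al<1$; see also \cite{LPS}.
\begin{itemize}
\item[(A)] There are no shocks: the gradient cannot blow up while the solution stays bounded. They note that this is asserted without proof in \cite{KZ}.
\item[(B)] Solutions are global for $\al>\frac12$.
\item[(C)] Some solutions blow up for $\al\le\frac12$.
\end{itemize}
Our first result proves (A) in the energy-subcritical range.

\begin{theorem}\label{THM:1}
Let $\M=\R$, $\frac13<\al\le1$, and $s>\frac32$. If the solution to \eqref{eq} with data $\uin\in H^s(\R)$ has $T^*<\infty$, then
\[
\limsup_{t\to T^*}\|u(t)\|_{L^\infty}=\infty .
\]
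When $\al\le\frac12$, the same holds with $L^p$ in place of $L^\infty$, for every $p>\frac4{3\al-1}$.
\end{theorem}

There is no restriction on the size of the data. In particular, the theorem applies for $\frac13<\al\le\frac12$, where blow-up is expected.

Let us review earlier work for $\al<1$. Linares, Pilod, and Saut \cite{LPS} proved local well-posedness on $\R$ for $s>\frac32-\frac{3\al}8$. Molinet, Pilod, and Vento \cite{MPV1} lowered this to $s>\frac32-\frac{5\al}4$, which gave global solutions for $\al>\frac67$. The periodic problem was studied by J\"ockel \cite{Jo}. The closest result to ours is again due to Molinet, Pilod, and Vento \cite{MPV2}. On both $\R$ and $\T$, they proved local well-posedness for $s>1-\frac{3\al}4$ when $\al\ge\frac23$, and for $s>\frac32(1-\al)$ when $\frac13\le\al\le\frac23$. They also proved global well-posedness for $\al>\frac23$, in the energy space if $\al>\frac45$. For $\al\le\frac23$ these local results need at least half a derivative, while a bounded solution is only known to be bounded in $H^{\al/2}$.

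Our second result identifies a range in which the energy norm alone controls regularity.

\begin{theorem}\label{THM:2}
Let $s>\frac32$, and suppose that either $\M=\T$ and $\frac12<\al\le1$, or $\M=\R$ and $\frac5{11}<\al\le1$. Then $T^*$ has a positive lower bound depending only on $\al$, $s$, $L$, and an upper bound for $\|\uin\|_{H^{\al/2}}$. In particular:

\textup{(i)} For $\frac12<\al\le1$, the equation \eqref{eq} is globally well-posed in $H^s(\T)$.

\textup{(ii)} For $\frac5{11}<\al<\frac12$, there is $\varepsilon_0=\varepsilon_0(\al,L)>0$ such that every $\uin\in H^s(\R)$ with $\|\uin\|_{H^{\al/2}}\le\varepsilon_0$ gives a global solution in $H^s(\R)$.
\end{theorem}

Part (i) is the periodic form of (B). Part (ii) concerns mass-supercritical equations, and it needs neither spatial localization nor smallness of the slope of the data. The proof gives a global solution whenever \eqref{cons} bounds the $H^{\al/2}$-norm and $(\M,\al)$ is as in the theorem.

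\smallskip

We now describe the strategy. We estimate the flow of mass into a narrow band of frequencies near $\ld$. After normal form reductions, a term of degree $n$ in this balance has a coefficient of order $\ld^{1-(n-3)\al}$. For a bounded solution, the terms of degree six are therefore harmless exactly when $\al>\frac13$. The terms of degree four and five need additional gains. These come from bilinear $L^2$ estimates for waves with different group velocities: because of the energy bound, a bilinear estimate for two waves of comparable frequency gains almost $\ld^{-\al}$. The main work, in Proposition \ref{PROP:source}, is to show that every quartic term contains two such gains and every quintic term contains one. This requires a second normal form reduction, which removes interactions with a very low frequency and with a third harmonic. It also requires two cancellations for waves with nearly equal velocities.

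Several ingredients come from earlier work. Removing only the bounded part of a normal form \cite{Sh}, and keeping a transport term, follows Ifrim and Tataru \cite{IT1}; see also \cite{AL}. A low-frequency cancellation like the first one in Lemma \ref{LEM:F} is central to the modified energies of \cite{MPV1}. Deriving bilinear estimates from density-flux identities and interaction Morawetz functionals \cite{PV}, in a bootstrap with frequency envelopes \cite{Tao}, is the method developed by Ifrim and Tataru for cubic equations \cite{IT2,IT3,IT4}. The splitting of the diagonal quartic term into a flux and a controlled remainder, and the interpolation used for Theorem \ref{THM:2}, are adapted from \cite{IT2,IT3}.

\begin{remark}\label{REM:deep}
Our bounds depend on $q$ only through $L$. As a consequence, the deep-water limit holds globally in time in the setting of Theorem \ref{THM:2}\,(i). Namely, for fixed $\uin\in H^s(\T)$, the solutions with dispersion \eqref{depth} converge as $\delta\to\infty$ to the solution with $q=0$, in $C([0,T_0];H^{s'})$ for all $T_0>0$ and $s'<s$. See Section \ref{SEC:5}.
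\end{remark}

\begin{remark}
We do not treat (A) for $\al\le\frac13$, the periodic problem for $\al\le\frac12$, or (C). We do not claim that $\frac5{11}$ is optimal. All our results concern solutions in $H^s$ with $s>\frac32$; we do not prove uniqueness in the energy space.
\end{remark}

\section{Notations and preliminary estimates}

From now on $\frac13<\al\le1$. We set
\[
\om(\xi)=\xi|\xi|^\al,\qquad
p(\xi_1,\xi_2)=\frac{\om(\xi_1)-\om(\xi_2)}{\xi_1-\xi_2},\qquad
\Omega(\xi_1,\dots,\xi_n)=\om\Big(\sum_i\xi_i\Big)-\sum_i\om(\xi_i).
\]
Recall that, with absolute constants,
\begin{equation}\label{res}
|\Omega(\xi_1,\xi_2)|\sim\min(|\xi_1|,|\xi_2|,|\xi_1+\xi_2|)\,\max(|\xi_1|,|\xi_2|)^\al .
\end{equation}

We use three absolute constants: a large integer $m$, a small number $\kappa>0$, and a number $\eta>0$ much smaller than $\kappa$ and $1/m$. We fix $\kappa$ in Lemma \ref{LEM:C}, and $m$ and $\eta$ in Subsection \ref{SUB:bil}. The constants in $O(\eta)$, $O(m\eta)$, and $O(\kappa\,\cdot)$ are absolute. The constants in $\les$, $\sim$, and $\ll$ may depend on $m,\eta,\kappa$ and on the parameters $\al,\be,\ga,s,R,L$ below. They never depend on frequencies or on the parameters $A,\Ld,T$. We write $\ld^{a-}$ for $\ld^{a-\theta}$ with some $\theta=\theta(\al,\be,\ga)>0$. Such factors absorb powers of $\log\ld$.

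Let $\ld_k=e^{k\eta}$. Choose $0\le\phi\in C_c^\infty((e^{-\eta},e^\eta))$ with $\sum_{k\in\Z}\phi(\xi/\ld_k)=1$ for $\xi>0$. For real-valued $u$, set
\[
u_k=\phi(D/\ld_k)u,\quad U_k=u_k+\cj{u_k}\quad(k\ge1),\qquad U_0=2u_0=u-\sum_{k\ge1}U_k .
\]
Let $\varphi_k$ be the even symbol of $u\mapsto U_k$. We call its support the $k$th \emph{block}, and a product of blocks a \emph{box}. Two indices $k,j$ are \emph{separated} if $|k-j|\ge m$.

For functions on $[0,T]\times\M$, we let $\br{g_1\cdots g_n}$ be the supremum of $\|g_1\cdots g_n\|_{L^2_{T,x}}$ over independent spatial translations of the factors. We define $\br{\dx(g_1\cj{g_2})}$ in the same way.

A symbol $\sigma(\xi_1,\dots,\xi_n)$ and the corresponding $n$-linear operator $\sigma(g_1,\dots,g_n)$ are denoted by the same letter; the symbol $1$ gives the pointwise product. The \emph{size} of $\sigma$ on a set $E$ is the infimum of the total variations of the measures $\mu$ such that $\sigma(\xi)=\int e^{iy\cdot\xi}d\mu(y)$ on $E$. If $E$ contains the product of the Fourier supports of the $g_i$, then on both $\R$ and $\T$ we have
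\begin{equation}\label{avg}
\sigma(g_1,\dots,g_n)(x)=\int g_1(x+y_1)\cdots g_n(x+y_n)\,d\mu(y).
\end{equation}
Thus a multilinear expression obeys the translation-invariant bounds for the product, multiplied by its size. Size is submultiplicative and does not increase under linear substitutions. By the Hausdorff--Young and H\"older inequalities,
\begin{equation}\label{HY}
\text{size}(\sigma)\le C_n\sum_{\nu\in\{0,1\}^n}\|\partial^\nu\sigma\|_{L^{3/2}(\R^n)}
\end{equation}
for compactly supported $\sigma$. We use two consequences. First, if $h$ is smooth, then $h(\xi,|\xi_1|^\al)$ has finite size on bounded sets, since $|\xi_1|^{\al-1}\in L^{3/2}_{\rm loc}$. Second, by rescaling, a fixed smooth function differs from its value at the center of a cube of side $\vartheta\le1$ by a symbol of size $O(\vartheta)$ on that cube.

We will use the interaction Morawetz identity in the following form.

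\begin{lemma}\label{LEM:dc}
Suppose that $\dt\rho_i=\dx J_i+S_i$ on $[0,T]\times\M$ for $i=1,2$, where $\rho_i\in C^1_tL^1_x$ and $J_i\in C_tW^{1,1}_x$. Writing $\|\cdot\|$ for the $L^\infty_TL^1_x$-norm, we have
\begin{align*}
\Big|\int_0^T\!\!\int_\M(J_1\rho_2-\rho_1J_2)\,dxdt\Big|
&\les\|\rho_1\|\|\rho_2\|+\|S_1\|_{L^1_{T,x}}\|\rho_2\|+\|\rho_1\|\|S_2\|_{L^1_{T,x}}\\
&\quad+\mathbf 1_{\{\M=\T\}}\,T\big(\|J_1\|\|\rho_2\|+\|\rho_1\|\|J_2\|\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $H$ be a bounded function with $H'=\delta_0$ on $\R$, or $H'=\delta_0-\frac1{2\pi}$ on $\T$. The time derivative of $\iint H(y-x)\rho_1(x)\rho_2(y)\,dxdy$ equals
\[
\iint H'(y-x)\big(J_1(x)\rho_2(y)-\rho_1(x)J_2(y)\big)dxdy
\]
plus the terms containing $S_1$ and $S_2$. Integrate in time.
\end{proof}

\section{Normal form transform and nonlinear estimates}\label{SEC:3}

In this section $u$ is an $H^\infty$ solution to \eqref{eq}, $\Ld$ is a large parameter, and $k$ is an index with $\ld:=\ld_k>\Ld$.

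\subsection{Normal form transform}

Let $\psi$ be one of the two functions $\phi(\xi)$ and $\xi\phi(\xi)$. Let $\chi$ be a real, even, smooth function supported in $[-\eta,\eta]$ and equal to $1$ on $[-\frac\eta2,\frac\eta2]$. Write $\psi_k=\psi(\cdot/\ld)$ and $\chi_k=\chi(\cdot/\ld)$, and set
\[
a=2\chi_k(D)u,\qquad T_a=a\dx+\tfrac12(\dx a).
\]
Then $\psi_k(D)\dx(u^2)=T_a\psi_k(D)u+i\,n(u,u)$, where
\[
n(\xi_1,\xi_2)=(\xi_1+\xi_2)\psi_k(\xi_1+\xi_2)-\chi_k(\xi_1)\big(\xi_2+\tfrac{\xi_1}2\big)\psi_k(\xi_2)-\chi_k(\xi_2)\big(\xi_1+\tfrac{\xi_2}2\big)\psi_k(\xi_1).
\]
We define the first correction by $B=n/\Omega$. This symbol is real, symmetric, and supported in $|\xi_1+\xi_2-\ld|\le3\eta\ld$. By homogeneity, $\ld^\al B(\ld\xi_1,\ld\xi_2)$ does not depend on $k$.

\begin{lemma}\label{LEM:B}
At the scale $\ld=1$, the symbol $B$ has the following properties.

\textup{(i)} It is smooth off the coordinate axes. For $|\xi_1|\le\frac14$, it equals $h(\xi_1,\xi_2,|\xi_1|^\al)$ with $h$ real and smooth.

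\textup{(ii)} The function $b(\zeta,\xi)=B(\zeta,\xi-\zeta)$ satisfies $|\partial_\zeta^i\partial_\xi^jb|\le C_{ij}|\zeta|^{-\al-i}$ for $|\zeta|\ge4$.

Consequently, at a general scale $\ld$, the size of $B$ is $\les\max(\ld_l,\ld)^{-\al}$ when $\xi_1$ lies in the $l$th block.
\end{lemma}

\begin{proof}
Smoothness off the axes follows from \eqref{res}. Since $n(0,\xi_2)=0$, the quotient $n/\xi_1$ is smooth. For $|\xi_1|\le\frac14$, the function $\Omega/\xi_1=p(\xi_1+\xi_2,\xi_2)-|\xi_1|^\al$ is bounded below on the support of $n$. This proves (i). For $|\zeta|\ge4$ we have $b=\psi(\xi)/(\xi^\al-p(\zeta,\zeta-\xi))$, which gives (ii). The last claim follows from \eqref{HY} and scaling.
\end{proof}

Omitting for the moment the terms with $\QQ$, we obtain
\[
(\dt-i\om(D)-T_a)\big(\psi_k(D)u+B(u,u)\big)=2B(u,\dx(u^2))-T_aB(u,u)=iF(u,u,u),
\]
where $F$ is the real symmetric symbol
\begin{equation}\label{F}
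F=\frac13\sum_{\rm cyclic}\Big\{2(\xi_2+\xi_3)B(\xi_1,\xi_2+\xi_3)-\chi_k(\xi_1)(\xi_1+2\xi_2+2\xi_3)B(\xi_2,\xi_3)\Big\}.
\end{equation}
It is supported in $|\xi_1+\xi_2+\xi_3-\ld|\le4\eta\ld$.

Given a triple $\mathbf l=(l_1,l_2,l_3)$, let $n_1\ge\dots\ge n_4$ be the rearrangement of $l_1,l_2,l_3,k$, and let $N_i=\ld_{n_i}$. We only consider triples for which $F$ is not identically zero on the box of $\mathbf l$. On the support of $F$ in this box, list $\xi_1,\xi_2,\xi_3,-(\xi_1+\xi_2+\xi_3)$ in the corresponding order as $\zeta_1,\dots,\zeta_4$. Then $\sum\zeta_i=0$ and $|\zeta_i|=N_i(1+O(\eta))$, except that $|\zeta_i|\le2$ if $n_i=0$. In particular, $N_1\sim N_2$.

\begin{lemma}\label{LEM:F}
On the box of $\mathbf l$, the size of $F$ is $\les N_3\max(N_3,\ld)^{-\al}$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:B}, the two terms displayed in \eqref{F} have sizes $\les\max(\ld_{l_1},\ld)^{1-\al}$ and $\les\ld^{1-\al}$, respectively. This suffices if $N_3\sim N_1$. Suppose that $N_3\ll N_1$.

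\smallskip\noindent
$\bullet$ {\bf Case 1:} $\ld\sim N_1$. We may assume that $|\xi_1|,|\xi_2|\les N_3$. Then $\chi_k(\xi_1)=\chi_k(\xi_2)=1$ and $\chi_k(\xi_3)=0$. Up to terms in which $B$ is multiplied by $\xi_1$ or $\xi_2$, the symbol $3F$ equals
\[
2\xi_3\big(B(\xi_1,\xi_3+\xi_2)-B(\xi_1,\xi_3)\big)+2\xi_3\big(B(\xi_2,\xi_3+\xi_1)-B(\xi_2,\xi_3)\big).
\]
By Lemma \ref{LEM:B}\,(i), $\partial_2B$ has size $\les\ld^{-1-\al}$ when its first argument is $\ll\ld$. The fundamental theorem of calculus then gives the bound $N_3\ld^{-\al}$.

\smallskip\noindent
$\bullet$ {\bf Case 2:} $\ld\le N_3$. We may assume that $|\xi_1|\les N_3$ and $|\xi_2|\sim|\xi_3|\sim N_1$. The two terms displayed in \eqref{F} have size $\les N_3^{1-\al}$. With $\xi=\xi_1+\xi_2+\xi_3$, the other cyclic terms add up to
\[
2\xi\,b(\xi_2,\xi)+2\big((\xi_1+\xi_2)\,b(\xi_1+\xi_2,\xi)-\xi_2\,b(\xi_2,\xi)\big).
\]
By Lemma \ref{LEM:B}\,(ii) and the fundamental theorem of calculus, this has size $\les N_3N_1^{-\al}$.
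\end{proof}

We call $\mathbf l$ \emph{nonresonant} if
\begin{equation}\label{nr}
\text{(a)}\ \ N_4\le\kappa N_3,\qquad\text{or}\qquad\text{(b)}\ \ n_2-n_4<m\ \text{ and }\ N_1\ge2N_2,
\end{equation}
and \emph{resonant} otherwise. We define the second correction by
\[
C(\xi_1,\xi_2,\xi_3)=\sum_{\mathbf l\text{ nonresonant}}\varphi_{l_1}(\xi_1)\varphi_{l_2}(\xi_2)\varphi_{l_3}(\xi_3)\,\frac{F(\xi_1,\xi_2,\xi_3)}{\Omega(\xi_1,\xi_2,\xi_3)} .
\]

\begin{lemma}\label{LEM:C}
The symbol $C$ is real and symmetric. On the box of any triple, its size is $\les N_1^{-\al}\max(N_3,\ld)^{-\al}$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:F} and the bounded overlap of the blocks, it suffices to show that $1/\Omega$ has size $\les(N_1^\al N_3)^{-1}$ on the support of each summand. Note that $\Omega=-\sum\om(\zeta_i)$.

In case (b), the numbers $\zeta_2,\zeta_3,\zeta_4$ have the same sign and $\zeta_1=-3\zeta_2(1+O(m\eta))$. Hence $|\Omega|=(3^{1+\al}-3+O(m\eta))N_2^{1+\al}$, and $\Omega$ is smooth at the scale $N_1$.

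In case (a), we have
\[
\Omega=\om(\zeta_2+\zeta_3+\zeta_4)-\om(\zeta_2)-\om(\zeta_3)-\om(\zeta_4)=\Omega(\zeta_2,\zeta_3)+O(\kappa N_1^\al N_3).
\]
By \eqref{res}, we can fix $\kappa$ so that $|\Omega|\sim N_1^\al N_3$, also on slightly enlarged blocks. In the variables $(\zeta_2/N_1,\zeta_3/N_3,\zeta_4/N_3)$, all derivatives $\partial^\nu\Omega$ with $\nu\in\{0,1\}^3$ are $O(N_1^\al N_3)$. Insert a cutoff to the enlarged blocks, with $\zeta_4$ cut off at the scale $\kappa N_3$, and apply \eqref{HY}.
\end{proof}

We now define the new unknown
\begin{equation}\label{v}
v=\psi_k(D)u+Z,\qquad Z=B(u,u)+C(u,u,u).
\end{equation}
Its frequencies lie in $\ld[1-4\eta,1+4\eta]$, and it satisfies
\begin{equation}\label{veq}
(\dt-i\om(D)-T_a)v=f:=f_3+f_4+f_q,
\end{equation}
where
\begin{align*}
f_3&=i\sum_{\mathbf l\text{ resonant}}F(U_{l_1},U_{l_2},U_{l_3}),\\
f_4&=3C(u,u,\dx(u^2))-T_aC(u,u,u),\\
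f_q&=\psi_k(D)\QQ u+2B(u,\QQ u)+3C(u,u,\QQ u).
\end{align*}

\begin{lemma}\label{LEM:f4}
Consider the piece of $f_4$ with inputs $U_{l_1},\dots,U_{l_4}$, and let $M_1\ge\dots\ge M_5$ be the rearrangement of $\ld_{l_1},\dots,\ld_{l_4},\ld$. This piece has size $\les M_1^{1-\al}\max(M_4,\ld)^{-\al}\log M_1$.
\end{lemma}

\begin{proof}
The term $T_aC$ has size $\les\ld^{1-2\al}$, and $M_4\les\ld$ for this term. In $C(U_{l_1},U_{l_2},\dx(U_{l_3}U_{l_4}))$, split the third argument into $O(\log M_1)$ blocks at frequencies $\mu\les M_1$. Let $\nu$ be the median of $\ld_{l_1},\ld_{l_2},\ld$, so that $\nu\ge M_4$. By Lemma \ref{LEM:C}, each term has size $\les\mu N_1^{-\al}\max(N_3,\ld)^{-\al}$. If $\mu\ge\nu$, then $N_1\ge\mu$ and $N_3\ge\nu$. If $\mu<\nu$, then $N_1\ge\max(\nu,\ld)$ and $N_3\ge\mu$. In both cases the size is $\les\mu^{1-\al}\max(\nu,\ld)^{-\al}$.
\end{proof}

\subsection{Product estimates}

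Fix exponents $\be\ge0$ and $\ga>0$ such that
\begin{equation}\label{par}
1-2\al<\be<\al-4\ga,\qquad\text{with $\be=0$ if $\M=\T$.}
\end{equation}
Given $s>\frac32$ and $A\ge R\ge1$, set
\[
d_l=\ld_l^{-\al/2},\qquad c_l=\min(Rd_l,A\ld_l^{-s}),\qquad
Y_{l,j}=Y_{j,l}=\ld_l^{-\be/2}c_ld_j\ \ (j\le l),\qquad Y_l=Y_{l,l}.
\]
We have $\ld_l^{-s}\le c_l\les d_l$, and $c_l\sim c_j$ if $\ld_l\sim\ld_j$. The ratio $c_l/d_l$ is nonincreasing. Hence, for $\ld_l\ges\ld$ and any $j$,
\begin{equation}\label{mono}
c_l^2\les(\ld/\ld_l)^\al c_k^2,\qquad Y_{l,j}\les Y_{k,j},\qquad \ld_l^\al Y_l\les\ld^\al Y_k .
\end{equation}

In the rest of this section, we assume that $T\le1$ and that, for all $l,j\ge0$,
\begin{align}
\|u_l\|_{L^\infty_TL^2_x}&\le2c_l,\label{H1}\\
\br{u_lu_j}&\le2Y_{l,j}&&\text{if }|l-j|\ge m,\label{H2}\\
\br{\dx(u_l\cj{u_j})}&\le2\ld_lY_{l,j}&&\text{if }0\le l-j<m,\label{H3}\\
\|u_l\|_{L^4_TL^\infty_x}&\les\ld_l^\ga.\label{H4}
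\end{align}
Bernstein's and H\"older's inequalities, together with $\al>\frac13$ and \eqref{par}, give
\begin{align}
\|u_l\|_{L^\infty_{T,x}}&\les\ld_l^{(1-\al)/2}=\ld_l^{\al-},\label{Linf}\\
\br{u_lu_{l'}u_{l''}}&\les c_l\ld_l^{2\ga}=\ld_l^{\al-}Y_l\qquad\text{if }\ld_{l'},\ld_{l''}\les\ld_l,\label{tri}\\
\ld_l^{1-\al}Y_l^2&=\ld_l^{1-2\al-\be}c_l^2=\ld_l^{0-}c_l^2.\label{gain}
\end{align}

The next lemma shows that the correction $Z=Z_k$ in \eqref{v} is small. Note that \eqref{Z2} does not require separation.

\begin{lemma}\label{LEM:Z}
For either choice of $\psi$, we have
\begin{align}
\|Z_k\|_{L^\infty_TL^2_x}&\les\ld^{0-}c_k,\qquad\|Z_k\|_{L^4_TL^\infty_x}\les1,\label{Z1}\\
\br{Z_ku_j}+\br{Z_kZ_j}&\les\ld^{0-}Y_{k,j}\qquad\text{for all $j$,}\label{Z2}
\end{align}
where the term with $Z_j$ is present only if $\ld_j>\Ld$. Moreover, $\|f_q\|_{L^\infty_TL^2_x}\les c_k$.
\end{lemma}

\begin{proof}
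In $C(U_l,U_{l'},U_{l''})$ with $l\ge l'\ge l''$, we have $N_1\sim\ld_l$ and $N_3\ge\ld_{l''}$. Bound the last factor by \eqref{Linf} and use $\sum_{l''}\ld_{l''}^{(1-3\al)/2}\les1$. Lemmas \ref{LEM:B} and \ref{LEM:C} then give the pointwise bound
\begin{equation}\label{Zpt}
|Z_k(t,x)|\les\sum_{\ld_l\ges\ld}\ \sum_{l'\le l}\ld_l^{-\al}\int|u_l(t,x+y)\,u_{l'}(t,x+y')|\,d\mu_{l,l'}(y,y')
\end{equation}
with probability measures $\mu_{l,l'}$. By \eqref{Linf}, $\ld_l^{-\al}\sum_{l'\le l}\|u_{l'}\|_{L^\infty_{T,x}}\les\ld_l^{(1-3\al)/2}\log(2\ld_l)$. This proves \eqref{Z1}, since $\ga<\frac{3\al-1}4$. The $L^2$ bound uses only \eqref{H1} and Bernstein's inequality, which also apply to $\QQ u$. This gives the bound on $f_q$.

For $\br{Z_ku_j}$, consider the $l$th term of \eqref{Zpt}. If $l$ and $j$ are separated, use \eqref{Linf} for $u_{l'}$ and \eqref{H2} for $u_lu_j$. Otherwise, use \eqref{tri}. In both cases the contribution is $\les\ld_l^{0-}Y_{l,j}$, and we sum with \eqref{mono}. Finally, applying \eqref{Zpt} to $Z_j$ gives $\br{Z_kZ_j}\les\sum_{\ld_l\ges\ld_j}\ld_l^{0-}\br{Z_ku_l}\les\ld^{0-}Y_{k,j}$.
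\end{proof}

For both choices of $\psi$, the function $\psi_k(D)u$ is obtained from $u_k$ by a multiplier of bounded size. Hence \eqref{H1}--\eqref{tri} remain true, up to constants, when any of the factors is replaced by the corresponding function $v$. We use this without further comment.

\subsection{Nonlinear estimates}

Let
\[
u_*=\sum_{|l-k|\le10m}u_l,\qquad U_*=u_*+\cj{u_*},\qquad g=\sum_{\ld_l\le\eta\ld}U_l .
\]
From \eqref{H2}, \eqref{H3}, and Bernstein's inequality, we have
\begin{equation}\label{star}
\br{\dx(u_*\cj{u_*})}+\br{u_*\,\dx g}\les\ld Y_k .
\end{equation}
The following proposition is the main estimate of the paper.

\begin{proposition}\label{PROP:source}
Let $f$ be as in \eqref{veq} for either choice of $\psi$. Let $G$ be the function \eqref{v} for either choice, not necessarily the same one. Then
\[
\Re(f\cj G)=\dx J+S,\qquad\|S\|_{L^1_{T,x}}\les(\ld^{0-}+T)c_k^2,
\]
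where $J$ is a real quartic expression in $u_*$ and $\cj{u_*}$ of size $\les\ld^{-\al}\log\ld$.
\end{proposition}

\begin{proof}
Write $G=\wt\psi_k(D)u_*+\wt Z$ with $\wt Z=\wt B(u,u)+\wt C(u,u,u)$. We call a term \emph{acceptable} if its $L^1_{T,x}$-norm is $\les\ld^{0-}c_k^2$. By \eqref{gain}, a bound of the form $\ld^{1-\al}(\log\ld)^{O(1)}Y_k^2$ suffices. By Lemma \ref{LEM:Z}, $\|f_q\cj G\|_{L^1_{T,x}}\les Tc_k^2$, so it remains to treat $f_3$ and $f_4$.

\medskip\noindent
$\bullet$ {\bf Step 1:} \emph{Off-diagonal quartic terms.}
Call $\mathbf l$ diagonal if $|l_i-k|\le10m$ for $i=1,2,3$. Diagonal triples are resonant.

Let $\mathbf l$ be resonant and not diagonal. We claim that $n_1-n_3\ge m$ and $n_2-n_4\ge m$. Otherwise, three of the $|\zeta_i|$ agree up to a factor $1+O(m\eta)$. (These three cannot be $O(1)$, since $\ld$ is large.) Because $\sum\zeta_i=0$, the fourth is then close to their common value or to three times that value. In the first case $\mathbf l$ is diagonal, and in the second case (b) in \eqref{nr} holds. This proves the claim.

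We also have $N_3\sim N_4$, since (a) in \eqref{nr} fails. By Lemma \ref{LEM:F}, \eqref{H2}, and \eqref{mono},
\begin{align*}
\|F(U_{l_1},U_{l_2},U_{l_3})\cj G\|_{L^1_{T,x}}
&\les N_3\ld^{-\al}Y_{n_1,n_3}Y_{n_2,n_4}\\
&\les N_3^{1-\al}\ld^{-\al}N_1^{-\be}c_{n_1}^2\les N_1^{1-2\al-\be}c_k^2 .
\end{align*}
There are $O((\log N_1)^2)$ triples for each $n_1$, and $N_1\ge\ld$. So the sum is acceptable.

Since $\chi_k(D)U_*=0$ and the output frequency is close to $\ld$, the diagonal triples add up to
\begin{equation}\label{fstar}
f_*=4B\big(u_*,\dx|u_*|^2\big)+2B\big(\cj{u_*},\dx(u_*^2)\big).
\end{equation}
This expression has size $\les\ld^{1-\al}$.

\medskip\noindent
$\bullet$ {\bf Step 2:} \emph{The diagonal quartic term $\Re\big(f_*\,\cj{\wt\psi_k(D)u_*}\big)$.}
This is a quartic expression in $(u_*,\cj{u_*},u_*,\cj{u_*})$. Denote the frequencies by $\ld(\xi_1,-\xi_2,\xi_3,-\xi_4)$, so that $\xi_i=1+O(m\eta)$, and factor $\ld^{1-\al}$ out of the symbol. Let $\Delta=\xi_1-\xi_2+\xi_3-\xi_4$. Let $\mathcal I$ be the class of symbols
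\begin{equation}\label{ideal}
\Delta\sigma_0+(\xi_1-\xi_2)(\xi_3-\xi_4)\sigma_1+(\xi_3-\xi_2)(\xi_1-\xi_4)\sigma_2+\ld^{-2}\sigma_3,
\end{equation}
where each $\sigma_i$ has size $\les\log\ld$.

A symbol in $\mathcal I$ gives a contribution of the required form. Indeed, the first term of \eqref{ideal} gives $\dx J$. The next two have $L^1$-norm $\les\ld^{1-\al}(\log\ld)Y_k^2$ by \eqref{star}. The last has $L^1$-norm $\les\ld^{-2\al}(\log\ld)c_k^2$ by \eqref{H1} and \eqref{Linf}.

We claim that a product of any two differences $\xi_i-\xi_j$, multiplied by a symbol of bounded size, belongs to $\mathcal I$. Every difference is a linear combination of $\Delta$, $X_1=\xi_1-\xi_2$, and $X_2=\xi_3-\xi_2$. We have
\begin{gather*}
X_1^2=X_1\Delta-X_1(\xi_3-\xi_4),\qquad X_2^2=X_2\Delta-X_2(\xi_1-\xi_4),\\
X_1X_2=(X_1^2+X_2^2+\ld^{-2})\cdot\frac{X_1X_2}{X_1^2+X_2^2+\ld^{-2}} .
\end{gather*}
By a dyadic decomposition in $(X_1,X_2)$, the last quotient has size $\les\log\ld$ on bounded sets. This proves the claim.

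The second term of \eqref{fstar} produces a symbol $ih(\xi_1,\dots,\xi_4)$ with $h$ real and smooth. The real part of this expression has the symbol
\[
\tfrac i2\big(h(\xi_1,\xi_2,\xi_3,\xi_4)-h(\xi_2,\xi_1,\xi_4,\xi_3)\big),
\]
which vanishes when all $\xi_i$ are equal. We may symmetrize it under $\xi_1\leftrightarrow\xi_3$ and under $\xi_2\leftrightarrow\xi_4$. Expand the result about the diagonal point whose coordinates all equal $\frac14\sum\xi_i$. By symmetry, the linear term is a smooth multiple of $\Delta$. The remainder is a sum of products of two differences with smooth coefficients. So the symbol belongs to $\mathcal I$.

By Lemma \ref{LEM:B}\,(i), the first term of \eqref{fstar} produces a symbol $i\tau h(\xi_1,\xi_2,\tau,|\tau|^\al)$, where $\tau=\xi_3-\xi_4$ and $h$ is smooth. Set $\tau'=\xi_1-\xi_2$ and $E(\xi,\tau)=\tau h(\xi,\xi,0,|\tau|^\al)$. By the claim, the symbol equals $iE(\xi_1,\tau)$ modulo $\mathcal I$. We may symmetrize under $(\xi_1,\xi_2)\leftrightarrow(\xi_3,\xi_4)$, which gives $\frac i2(E(\xi_1,\tau)+E(\xi_3,\tau'))$. By the claim again, we may replace $E(\xi_3,\tau')$ by $E(\xi_1,\tau')$. Since $E$ is odd in its second variable and $\tau+\tau'=\Delta$,
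\[
E(\xi_1,\tau)+E(\xi_1,\tau')=\Delta\int_0^1(\partial_2E)\big(\xi_1,r\tau-(1-r)\tau'\big)\,dr .
\]
Here $\partial_2E(\xi,\tau)$ is a smooth function of $(\xi,|\tau|^\al)$, so it has bounded size. Thus this symbol also belongs to $\mathcal I$.

\medskip\noindent
$\bullet$ {\bf Step 3:} \emph{Generic terms in $f_4\cj G$ and $f_*\cj{\wt Z}$.}
Consider a nonzero piece of $f_4$ as in Lemma \ref{LEM:f4}. With suitable signs, $\sum\pm M_i=O(\eta M_1)$. Call the piece \emph{exceptional} if three of its indices satisfy $|l_i-k|\le10m$ and the fourth satisfies $\ld_{l_i}\le\eta\ld$. Suppose that it is not exceptional. Let $c_{(1)}$ be the value of $c_l$ at $\ld_l=M_1$. We omit the factor $\log M_1$ from the bounds.

First let $M_4\le M_1/10$. Then $M_2\ge M_1/3$, so the indices of $M_2$ and $M_4$ are separated. Those of $M_1$ and $M_3$ are also separated, because three nearly equal numbers cannot cancel. Apply \eqref{H2} to these two pairs and \eqref{Linf} to the fifth factor. The product of the piece with $\cj G$ then has $L^1$-norm
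\[
\les M_1^{1-\al}\ld^{-\al}\cdot M_1^{-\be}c_{(1)}^2\,(M_3M_4)^{-\al/2}M_5^{(1-\al)/2}\les M_1^{1-2\al-\be}c_k^2 .
\]
Here we used $\al>\frac13$ and \eqref{mono}.

Next let $M_4>M_1/10$. Then two of the five indices are separated and both correspond to frequencies larger than $\eta\ld$. If $M_5>\eta\ld$, this holds because five nearly equal numbers cannot cancel. If $M_5\le\eta\ld$, it holds because the piece is not exceptional. The higher frequency of this pair is $\sim M_1$. Apply \eqref{H2} to the pair and \eqref{tri} to the other three factors. Since $2\ga<\frac{\al-\be}2$, the $L^1$-norm is
\[
\les M_1^{1-2\al}\cdot M_1^{-\be/2}c_{(1)}d_k\cdot c_{(1)}M_1^{2\ga}
\les M_1^{1-2\al-\be}(M_1/\ld)^{\al/2}c_{(1)}^2\les M_1^{1-2\al-\be}c_k^2 .
\]
Summing over all pieces, we see that the nonexceptional part of $f_4\cj G$ is acceptable.

We turn to $f_*\cj{\wt Z}$. By \eqref{tri}, \eqref{mono}, and Lemma \ref{LEM:C},
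\[
\|f_*\|_{L^2_{T,x}}\les\ld Y_k,\qquad
\|\wt C(u,u,u)\|_{L^2_{T,x}}\les\sum_{\ld_l\ges\ld}\ld^{-\al}\ld_l^{0-}Y_l\les\ld^{-\al}Y_k .
\]
So $f_*\cj{\wt C(u,u,u)}$ is acceptable. Now consider a nonzero piece $\wt B(U_l,U_{l'})$ with $l\ge l'$ and $\ld_{l'}>\eta\ld$. Its frequency is close to $\ld$, so one of $l,l'$ differs from $k$ by more than $11m$. Pair this factor with a factor of $f_*$ using \eqref{H2}, and apply \eqref{tri} and \eqref{mono} to the other three. The resulting bound is $\ld^{1-\al}\ld_l^{-\al}\cdot Y_k\cdot\ld^\al Y_k$, and the sum over $l$ and $l'$ is acceptable. The remaining pieces of $\wt B(u,u)$ add up to $2\wt B(u_*,g)$.

\medskip\noindent
$\bullet$ {\bf Step 4:} \emph{Exceptional quintic terms.}
The symbol $C$ vanishes when its three arguments have absolute value $\ld(1+O(m\eta))$. Therefore $C(U_*,U_*,U_*)=0$ and $C(U_*,U_*,\dx(U_*g))=0$. Also, $\chi_k(D)U_*=0$. Hence the exceptional part of $f_4$ equals $6C(U_*,g,\dx(U_*^2))$. Taking the output frequency into account, we are left with the real part of
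\begin{equation}\label{exc}
\Big(12C\big(u_*,g,\dx|u_*|^2\big)+6C\big(\cj{u_*},g,\dx(u_*^2)\big)\Big)\cj G+2f_*\,\cj{\wt B(u_*,g)} .
\end{equation}

Insert \eqref{fstar} into \eqref{exc}. The two terms containing $\dx|u_*|^2$ have $L^1$-norm
\[
\les\ld^{-2\al}(\log\ld)^2\cdot\ld Y_k\cdot\ld^\al Y_k
\]
by \eqref{star} and \eqref{tri}, so they are acceptable. The term $C(\cj{u_*},g,\dx(u_*^2))\cj{\wt Z}$ is also acceptable: apply \eqref{Z2} to $u_*\wt Z$ and \eqref{tri} to the other three factors. What remains is
\begin{equation}\label{exc2}
6C\big(\cj{u_*},g,\dx(u_*^2)\big)\,\cj{\wt\psi_k(D)u_*}+4B\big(\cj{u_*},\dx(u_*^2)\big)\,\cj{\wt B(u_*,g)} .
\end{equation}

In the first term of \eqref{exc2}, the arguments of $C$ are close to $-\ld$, $0$, and $2\ld$. All triples that meet this region satisfy (a) in \eqref{nr}. So $C=F/\Omega$ there, and $|\Omega|\sim\ld^{1+\al}$. Let $\ld\zeta$ be the frequency of $g$. By \eqref{F} and Lemma \ref{LEM:B}\,(i), the sum \eqref{exc2} is an expression in $(u_*,\cj{u_*},u_*,\cj{u_*},g)$ with symbol
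\[
i\ld^{1-2\al}h(\xi_1,\xi_2,\xi_3,\xi_4,\zeta,|\zeta|^\al),
\]
where $h$ is real, smooth, and independent of $k$. Since $g$ is real, the real part of \eqref{exc2} has the symbol
\begin{align*}
&\tfrac i2\ld^{1-2\al}\big(h(\xi_1,\xi_2,\xi_3,\xi_4,\zeta,|\zeta|^\al)-h(\xi_2,\xi_1,\xi_4,\xi_3,-\zeta,|\zeta|^\al)\big)\\
&\qquad=\ld^{1-2\al}\big((\xi_1-\xi_2)\sigma_1+(\xi_3-\xi_4)\sigma_2+\zeta\sigma_3\big),
\end{align*}
where the $\sigma_i$ have bounded size. Each of the three terms contains one of the two products in \eqref{star}, divided by $\ld$. By \eqref{tri}, its $L^1$-norm is $\les\ld^{1-2\al}\cdot Y_k\cdot\ld^\al Y_k$, which is acceptable.
\end{proof}

\section{A priori estimates for smooth solutions}\label{SEC:4}

\begin{proposition}\label{PROP:main}
Let $\be\ge0$ and $\ga>0$ satisfy \eqref{par}, and let $s>\frac32$ and $R\ge1$. There exists $T_1=T_1(\al,\be,\ga,s,R,L)\in(0,1]$ with the following property. Let $u$ be an $H^\infty$ solution to \eqref{eq} on $[0,T_0]$, where $T_0\le T_1$, such that for some $A\ge R$,
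\[
\|u_k(0)\|_{L^2}\le c_k=\min\big(R\ld_k^{-\al/2},A\ld_k^{-s}\big)\qquad\text{for all }k\ge0 .
\]
Assume that one of the following conditions holds:
\[
\textup{(I)}\ \ \|u_k\|_{L^4_{T_0}L^\infty_x}\le R\ld_k^\ga\ \text{ for all $k$;}\qquad\qquad
\textup{(II)}\ \ \ga\ge\frac{2-\be}6-\frac\al2 .
\]
Then $\|u_k(t)\|_{L^2}\le2c_k$ for all $k\ge0$ and $0\le t\le T_0$.
\end{proposition}

It is essential that $T_1$ does not depend on $A$. We take $T_1=\Ld^{-s-3}$, with $\Ld$ large, and argue by continuity.

Let $X(T)$ be the smallest constant that can replace the factor $2$ in \eqref{H1}--\eqref{H3} on $[0,T]$. Since $u\in C^1_tH^\infty_x$ and $c_k\ge\ld_k^{-s}$, the function $X$ is finite and continuous, and $X(0)\le1$. It therefore suffices to prove that
\begin{equation}\label{boot}
X(T)\le2\quad\Longrightarrow\quad X(T)\le1+O(\Ld^{0-}).
\end{equation}
In the rest of this section, we assume that $X(T)\le2$.

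We first check \eqref{H4}. In case (I) it is assumed. In case (II), apply the Gagliardo--Nirenberg inequality
\[
\|\rho\|_{L^\infty}\les\|\rho\|_{L^1}^{1/3}\|\dx\rho\|_{L^2}^{2/3}+\|\rho\|_{L^1}
\]
to $\rho=|u_k|^2$. With \eqref{H1} and \eqref{H3}, it gives $\|u_k\|_{L^6_TL^\infty_x}\les\ld_k^{(2-\be)/6}d_k\le\ld_k^\ga$. Thus all the results of Section \ref{SEC:3} are available.

\subsection{Low frequencies and mass estimates}

By \eqref{H1}, $\|u\|_{L^\infty_TL^2_x}\les1$. If $\ld_k\le\Ld$, the equation and Bernstein's inequality give
\begin{equation}\label{low}
\|\dt u_k\|_{L^1_TL^2_x}\les T\Ld^2\les\Ld^{-1}c_k .
\end{equation}
This improves \eqref{H1} for such $k$. If $j\le k$ and $\ld_k\les\Ld$, then
\[
\br{u_ku_j}\les T^{1/2}\Ld^{1/2}c_kd_j\les\Ld^{-1}Y_{k,j}.
\]
This improves \eqref{H2} and \eqref{H3} for such pairs.

Now let $\ld=\ld_k>\Ld$. Let $v$ and $v'$ be the functions \eqref{v} for $\psi=\phi$ and $\psi=\xi\phi$, with corrections $Z$ and $Z'$. Set
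\[
V=\ld v'=Dv+z,\qquad z=\ld Z'-DZ .
\]
Let $P(g_1,g_2)$ be the expression in $(g_1,\cj{g_2})$ with symbol $p(\xi_1,\xi_2)$, where $\xi_i$ is the frequency of $g_i$. Then $\cj{P(g_1,g_2)}=P(g_2,g_1)$. If $g_1$ and $g_2$ solve \eqref{veq} with right-hand sides $h_1$ and $h_2$, then
\[
\dt(g_1\cj{g_2})=\dx\big(P(g_1,g_2)+a\,g_1\cj{g_2}\big)+h_1\cj{g_2}+g_1\cj{h_2}.
\]
By Proposition \ref{PROP:source}, the densities $\rho^0=|v|^2$ and $\rho^1=\Re(V\cj v)$ satisfy
\begin{equation}\label{df}
\begin{split}
\dt\rho^0&=\dx\big(P(v,v)+a\rho^0+J^0\big)+S^0,\\
\dt\rho^1&=\dx\big(\Re P(V,v)+a\rho^1+\ld J^1\big)+\ld S^1 .
\end{split}
\end{equation}
Here $\|S^i\|_{L^1_{T,x}}\les\Ld^{0-}c_k^2$, and $J^i$ is quartic in $u_*,\cj{u_*}$ with size $\les\ld^{-\al}\log\ld$. Integrating the first identity and using \eqref{Z1}, we obtain
\begin{equation}\label{mass}
\|u_k\|_{L^\infty_TL^2_x}\le\big(1+O(\Ld^{0-})\big)c_k .
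\end{equation}

\subsection{Bilinear estimates}\label{SUB:bil}

Let $j\le k$ and $\ld=\ld_k>\Ld$, and write $Y=Y_{k,j}$. If $\ld_j>\Ld$, let $w,W,\wt z,\wt a,\wt\rho^{\,i},\wt J^i$ be the analogues of $v,V,z,a,\rho^i,J^i$ for the index $j$, all translated by the same arbitrary amount. They satisfy the analogue of \eqref{df}. If $\ld_j\le\Ld$, let $w$ be a translate of $u_j$. In that case we regard $\dt|w|^2$ as a source with zero flux; by \eqref{low}, its $L^1_{T,x}$-norm is $\les c_j^2$.

We record two bounds. To state them uniformly, we divide the identities for $\rho^1$ and $\wt\rho^{\,1}$ by $\ld$ and $\ld_j$, respectively.

First, by \eqref{Linf}, the total fluxes for the indices $k$ and $j$ are bounded in $L^\infty_TL^1_x$ by constant multiples of $\ld^\al c_k^2$ and $\ld^\al c_j^2$. So the right-hand side in Lemma \ref{LEM:dc}, for one density with index $k$ and one with index $j$, is
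\begin{equation}\label{rhs}
\les c_k^2c_j^2\big(1+\mathbf 1_{\{\M=\T\}}T\ld^\al\big)\les\Ld^{0-}\ld^\al Y^2 .
\end{equation}
Here we used $c_k^2c_j^2\les\ld^\be Y^2$ and $\be<\al$. This is the only place where we need $\be=0$ on the circle.

Second, the product of a quartic flux for one index with a density for the other index satisfies
\begin{equation}\label{flux}
\|(\text{quartic flux})\cdot(\text{density})\|_{L^1_{T,x}}\les\Ld^{0-}\ld^\al Y^2 .
\end{equation}
Indeed, if $k-j>11m$, apply \eqref{Linf} to two factors of the flux, and apply \eqref{H2} twice. If $k-j\le11m$, apply \eqref{tri} twice.

\medskip\noindent
$\bullet$ {\bf Case 1:} $k-j\ge m$.
Apply Lemma \ref{LEM:dc} to $|v|^2$ and $|w|^2$. By \eqref{Linf} and \eqref{H2}, the terms containing $a$ and $\wt a$ are $\les\ld^{\al-}Y^2$. With \eqref{rhs} and \eqref{flux}, we obtain
\begin{equation}\label{sep}
\Big|\int_0^T\!\!\int_\M\big(P(v,v)|w|^2-|v|^2P(w,w)\big)dxdt\Big|\les\Ld^{0-}\ld^\al Y^2,
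\end{equation}
where the term $P(w,w)$ is absent if $\ld_j\le\Ld$.

On the frequency support of $v$, the symbol $p-\om'(\ld)$ has size at most $C_0\eta\ld^\al$, with $C_0$ absolute. The analogous statement holds for $w$. Moreover, $\om'(\ld)-\om'(\ld_j)\ge\frac14m\eta\ld^\al$ as long as $m\eta\le1$. So the integral in \eqref{sep} is at least
\[
\tfrac14m\eta\ld^\al\|vw\|_{L^2_{T,x}}^2-2C_0\eta\ld^\al\br{vw}^2 .
\]
We fix $m\ge16C_0+10$. Taking the supremum over the translations of $w$, we get $\br{vw}\les\Ld^{0-}Y$. Then \eqref{Z2} gives
\begin{equation}\label{imp1}
\br{u_ku_j}\les\Ld^{0-}Y_{k,j}.
\end{equation}

\medskip\noindent
$\bullet$ {\bf Case 2:} $k-j<m$.
By the previous subsection, we may assume that $\ld_j>\Ld$. From \eqref{H3} and \eqref{Z2}, we have
\begin{equation}\label{near}
\br{\dx(v\cj w)}\les\ld Y,\qquad\br{zw}+\br{v\wt z}\les\ld^{1-}Y .
\end{equation}
Define
\[
\mathcal A(g_1,g_2,g_3,g_4)=\int_0^T\!\!\int_\M\big(P(g_1,g_2)\,g_3\cj{g_4}-g_1\cj{g_2}\,P(g_3,g_4)\big)dxdt .
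\]
Apply Lemma \ref{LEM:dc} to the pairs $(\rho^1,\wt\rho^{\,0})$ and $(\rho^0,\wt\rho^{\,1})$, and subtract. By \eqref{rhs} and \eqref{flux},
\begin{equation}\label{mor}
\begin{split}
\Big|\Re\big(\mathcal A(V,v,w,w)-\mathcal A(v,v,w,W)\big)
+\Re\int_0^T\!\!\int_\M(a-\wt a)(V\cj w-v\cj W)\,\cj v w\,dxdt\Big|&\\
\les\Ld^{0-}\ld^{1+\al}Y^2&.
\end{split}
\end{equation}
We have $V\cj w-v\cj W=D(v\cj w)+z\cj w-v\cj{\wt z}$, which has $L^2_{T,x}$-norm $\les\ld Y$ by \eqref{near}. Also, $\br{avw}+\br{\wt avw}\les\ld^{\al-}Y$ by \eqref{tri}. Hence the integral in \eqref{mor} is bounded by the right-hand side of \eqref{mor}.

In $\mathcal A$, the frequencies $\xi_i$ of $g_i$ satisfy $\xi_1-\xi_4=\xi_2-\xi_3$. The symbol of $\mathcal A$ is therefore
\[
p(\xi_1,\xi_2)-p(\xi_4,\xi_3)=(\xi_2-\xi_3)\,\Gamma,
\]
where
\[
\Gamma=\int_0^1\!\!\int_0^1\om''\Big(r'\big(r\xi_1+(1-r)\xi_2\big)+(1-r')\big(r\xi_4+(1-r)\xi_3\big)\Big)dr\,dr' .
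\]
All $\xi_i$ equal $\ld(1+O(m\eta))$. So $\Gamma-\om''(\ld)$ has size $O(m\eta)\ld^{\al-1}$, while $\om''(\ld)\ge\frac49\ld^{\al-1}$.

Substitute $V=Dv+z$ and $W=Dw+\wt z$ in \eqref{mor}. In the terms containing $z$ or $\wt z$, the factor $\xi_2-\xi_3$ differentiates a product of translates of $\cj v$ and $w$. By \eqref{near}, these terms are $\les\ld^{\al-1}\cdot\ld Y\cdot\ld^{1-}Y$. The remaining expression $\mathcal A(Dv,v,w,w)-\mathcal A(v,v,w,Dw)$ has the symbol $(\xi_1-\xi_4)(\xi_2-\xi_3)\Gamma$. Its real part is therefore at least
\[
\tfrac49\ld^{\al-1}\|\dx(v\cj w)\|_{L^2_{T,x}}^2-O(m\eta)\ld^{\al-1}\br{\dx(v\cj w)}^2 .
\]
We now fix $\eta$ small enough that this $O(m\eta)$ is below $\frac29$ and that the earlier smallness requirements hold. Taking the supremum over the translations of $w$, we get $\br{\dx(v\cj w)}\les\Ld^{0-}\ld Y$. By \eqref{Z2} and Bernstein's inequality,
\begin{equation}\label{imp2}
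\br{\dx(u_k\cj{u_j})}\les\Ld^{0-}\ld_kY_{k,j}.
\end{equation}

The low-frequency bounds, together with \eqref{mass}, \eqref{imp1}, and \eqref{imp2}, prove \eqref{boot}. Choosing $\Ld$ large completes the proof of Proposition \ref{PROP:main}.\hfill$\square$

\section{Absence of shocks and global regularity}\label{SEC:5}

Proposition \ref{PROP:main} extends to $H^s$ solutions, provided that in case (I) the hypothesis is replaced by the bound $\|u\|_{L^\infty_{T_0}L^{p}_x}\le cR$, where $p\in[2,\infty]$ satisfies $\frac1p\le\ga$ and $c>0$ is a small constant. To see this, approximate the data by sharp frequency truncations, which do not increase the norms $\|u_k(0)\|_{L^2}$. The resulting $H^\infty$ solutions converge to $u$ in $C([0,T_0];H^s)$, and hence in $C([0,T_0];L^p)$. By Bernstein's inequality, they eventually satisfy (I). Note also that the conclusion of the proposition implies
\begin{equation}\label{lip}
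\|\dx u(t)\|_{L^\infty}\les\sum_k\ld_k^{3/2}c_k\les A .
\end{equation}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Suppose that $T^*<\infty$ and $\sup_{t<T^*}\|u(t)\|_{L^p}<\infty$, where $p=\infty$ or $p$ is as in the statement. Since $p>3$ and the mass is conserved, $\|u(t)\|_{L^3}$ is bounded. By \eqref{q} and the conservation of the Hamiltonian, $\|u(t)\|_{H^{\al/2}}$ is bounded as well.

Choose $\ga>0$ with $\frac1p\le\ga$ and $4\ga<\min(3\al-1,\al)$. Then choose $\be$ with
\[
\max(0,1-2\al)<\be<\al-4\ga .
\]
Let $R\ge1$ be a sufficiently large multiple of $\sup_{t<T^*}(\|u(t)\|_{H^{\al/2}}+\|u(t)\|_{L^p})$. Let $T_1$ be given by Proposition \ref{PROP:main}, and set $t_0=\max(0,T^*-T_1)$. Since $u(t_0)\in H^s$, the assumption on the data holds at time $t_0$ for some $A$. Case (I) of the proposition then applies on every compact subinterval $[t_0,t_1]$ of $[t_0,T^*)$, with the same $A$. By \eqref{lip}, $\|\dx u\|_{L^\infty}$ is bounded up to $T^*$. This contradicts \eqref{BKM}.
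\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
We can find $\ga>0$ satisfying (II) and \eqref{par} as soon as
\[
\be\ge0,\qquad 1-2\al<\be<\min(\al,9\al-4),
\]
because $\frac{2-\be}6-\frac\al2<\frac{\al-\be}4$ is equivalent to $\be<9\al-4$. On $\R$, such a $\be$ exists for $\al>\frac5{11}$. On $\T$, the value $\be=0$ is admissible for $\al>\frac12$. Take $R\sim1+\|\uin\|_{H^{\al/2}}$ and $A\sim R+\|\uin\|_{H^s}$. Proposition \ref{PROP:main}, \eqref{lip}, and \eqref{BKM} show that $T^*>T_1$. This is the first assertion.

For (i) and (ii), it remains to bound $y(t)=\|u(t)\|_{H^{\al/2}}$ uniformly in time, since we can then iterate with a fixed time step. By \eqref{cons}, \eqref{q}, and the Gagliardo--Nirenberg inequality,
\[
y(t)^2\les y(0)^2+y(0)^3+\|\uin\|_{L^2}^{3-1/\al}\,y(t)^{1/\al}.
\]
If $\al>\frac12$, then $\frac1\al<2$, so $y$ is bounded. If $\al<\frac12$ and $y(0)$ is small, a continuity argument gives $y(t)\les y(0)$.
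\end{proof}

Finally, we justify Remark \ref{REM:deep}. In the iteration above, $R$ and $T_1$ are uniform in $\delta\ge1$, and $A$ at most doubles at each step. Hence the solutions $u^\delta$ with dispersion \eqref{depth}, and the solution $u$ with $q=0$, are uniformly bounded in $H^{s'}$ on $[0,T_0]$ for every $s'<s$. The standard estimate for the difference reads
\[
\frac d{dt}\|u^\delta-u\|_{L^2}^2\les\|\dx(u^\delta+u)\|_{L^\infty}\|u^\delta-u\|_{L^2}^2+\|q_\delta\|_{L^\infty}\|u\|_{L^2}\|u^\delta-u\|_{L^2}.
\]
Since $\|q_\delta\|_{L^\infty}\les\delta^{-1-\al}$, Gr\"onwall's inequality gives convergence in $L^2$. Interpolation gives convergence in $H^{s'}$.

\begin{thebibliography}{99}

\bibitem{ABFS} L.~Abdelouhab, J.~L.~Bona, M.~Felland, J.-C.~Saut, \emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D 40 (1989), 360--392.

\bibitem{AL} A.~Ai, G.~Liu, \emph{The dispersion generalized Benjamin--Ono equation}, arXiv:2407.01472.

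\bibitem{BS} J.~L.~Bona, R.~Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A 278 (1975), 555--601.

\bibitem{CLOP} A.~Chapouto, G.~Li, T.~Oh, D.~Pilod, \emph{Deep-water limit of the intermediate long wave equation in $L^2$}, arXiv:2311.07997.

\bibitem{Hur} V.~M.~Hur, \emph{Wave breaking in the Whitham equation}, Adv. Math. 317 (2017), 410--437.

\bibitem{IS} M.~Ifrim, J.-C.~Saut, \emph{The lifespan of small data solutions for intermediate long wave equation (ILW)}, Comm. Partial Differential Equations 50 (2025).

\bibitem{IT1} M.~Ifrim, D.~Tataru, \emph{Well-posedness and dispersive decay of small data solutions for the Benjamin--Ono equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 297--335.

\bibitem{IT2} M.~Ifrim, D.~Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, arXiv:2205.12212.

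\bibitem{IT3} M.~Ifrim, D.~Tataru, \emph{Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, arXiv:2210.17007.

\bibitem{IT4} M.~Ifrim, D.~Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052.

\bibitem{Jo} N.~J\"ockel, \emph{Well-posedness of the periodic dispersion-generalized Benjamin--Ono equation in the weakly dispersive regime}, arXiv:2305.05638.

\bibitem{Kato} T.~Kato, \emph{Quasi-linear equations of evolution, with applications to partial differential equations}, Lecture Notes in Math. 448, Springer, 1975, 25--70.

\bibitem{KLPS} C.~Klein, F.~Linares, D.~Pilod, J.-C.~Saut, \emph{On Whitham and related equations}, arXiv:1706.08712.

\bibitem{KS} C.~Klein, J.-C.~Saut, \emph{A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation}, arXiv:1401.1390.

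\bibitem{KZ} E.~A.~Kuznetsov, V.~E.~Zakharov, \emph{Nonlinear coherent phenomena in continuous media}, Lecture Notes in Phys. 542, Springer, 2000.

\bibitem{LPS} F.~Linares, D.~Pilod, J.-C.~Saut, \emph{Dispersive perturbations of Burgers and hyperbolic equations I: local theory}, SIAM J. Math. Anal. 46 (2014), 1505--1537.

\bibitem{MPV1} L.~Molinet, D.~Pilod, S.~Vento, \emph{On well-posedness for some dispersive perturbations of Burgers' equation}, arXiv:1702.03191.

\bibitem{MPV2} L.~Molinet, D.~Pilod, S.~Vento, \emph{Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation}, arXiv:2506.17801.

\bibitem{OP} S.-J.~Oh, F.~Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{PV} F.~Planchon, L.~Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

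\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem{Tao} T.~Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\mathbf R)$}, J. Hyperbolic Differ. Equ. 1 (2004), 27--49.

\end{thebibliography}

\end{document}
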